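\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\brk}{{\breve k}}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\bK}{\mathbf K}
\newcommand{\bp}{\mathbf p}
\newcommand{\bi}{\mathbf i}
\newcommand{\sT}{\mathsf T}
\newcommand{\sq}{\mathsf q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Lef}{\mathfrak L}
\newcommand{\vr}{{\mathrm{vreg}}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
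\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\AS}{AS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Character sheaves on parahorics over any residue field]{Character sheaves on parahoric subgroups over an arbitrary residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the character sheaf attached to a character of an unramified maximal torus by a single induction, in every residue characteristic. We prove that its Frobenius trace is, up to sign, the deep level Deligne--Lusztig character defined by the inducing subgroup. There is no hypothesis on $p$, on $q$, on the torus or on the character. For an elliptic torus and a convex Borel subgroup, this character is the one defined by Lusztig. We show by a counterexample that the last assertion fails for general Borel subgroups.
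\end{abstract}

\maketitle

\section{Introduction}

For a finite reductive group, Deligne--Lusztig characters are Frobenius traces of induced character sheaves. Lusztig \cite{Lu90} proved this under a restriction on $q$, which Shoji \cite{Sh95} removed. Bezrukavnikov and Chan \cite{BC24} constructed character sheaves on Moy--Prasad quotients of parahoric subgroups and obtained the analogous comparison for generic characters. Ivanov, Nie and Yu \cite{INY25} rebuilt these sheaves by one induction from an Iwahori-like subgroup, and treated regular characters of elliptic tori. Z.~Yu \cite{Yu26} then treated arbitrary characters. These works rely on a Howe factorization, which need not exist for small $p$, and their comparison theorems require $q$ to be large. On the side of representations, Liu, Nie and Yu \cite{LNYa,LNYb} have recently dispensed with Howe factorizations.

Here we prove the perversity theorem and the comparison theorem for all $p$ and all $q$. We also settle, in the negative, whether the comparison holds for Lusztig's original varieties with an arbitrary Borel subgroup.

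\subsection{Notation}
Let $k$ be a non-archimedean local field with uniformizer $\varpi$ and residue field $\BF_q$ of characteristic $p$, and fix a prime $\ell\ne p$. We write $\brk$ for the completed maximal unramified extension and $F$ for its Frobenius. Let $G$ be a connected reductive $k$-group, $T$ a maximal $k$-torus that splits over $\brk$, and $\mathbf x$ an $F$-fixed point of its apartment. Fix an integer $r\ge0$. For a subgroup $H$ of $G$, let $H_{s:r}$ be the corresponding subgroup of $G_{\mathbf x,s}/G_{\mathbf x,r+}$, as in \cite{CI21}, and put $H_r=H_{0:r}$. Set $d=\dim G_r$. Let $\Phi$ be the set of roots of $T$, with root subgroups $G^\alpha$. Let $B=TU$ be any Borel subgroup over $\brk$, and let $\ov U$ be opposite to $U$.

Let $\phi$ be any character of $T_r^F$ and $\CL_\phi$ its multiplicative local system on $T_r$. For $\alpha\in\Phi$, let $r_\alpha$ be the least integer $j\ge0$ such that $(\alpha^\vee)^*\CL_\phi$ is trivial on $1+\varpi^{j+1}\mathcal O_\brk$. Then $r_\alpha=r_{-\alpha}=r_{F\alpha}\le r$. Following \cite{LNYa,LNYb}, put
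\[
\CK=\langle T_r,\ G^\alpha_{r_\alpha/2:r}\rangle_{\alpha\in\Phi},\qquad
\CK^+=\langle T_{0+:r},\ G^\alpha_{(r_\alpha/2)+:r}\rangle_{\alpha\in\Phi},\qquad
\CI=(\CK^+\cap\ov U_r)\,T_r\,(\CK\cap U_r).
\]
If $\phi$ has a Howe factorization $(G^i,\phi_i,r_i)$, then $r_\alpha=r_{i-1}$ for the roots of $G^i$ outside $G^{i-1}$, and these are the groups of \cite{INY25}. In general $\CI$ is a group, and the pull-back $\CL_\CI$ of $\CL_\phi$ under the projection to the middle factor is multiplicative (see \S\ref{sec:groups}).

\subsection{Character sheaves}
Let $\pi$ be the first projection of $\{(g,h\CI)\in G_r\times G_r/\CI;\ h^{-1}gh\in\CI\}$. Let $\wt\CL_\CI$ be the local system on this variety obtained by evaluating $\CL_\CI$ at $h^{-1}gh$, and put
\[
\bK_\phi=\pi_!\wt\CL_\CI[d].
\]
When $\phi$ has a Howe factorization, this is the complex $\mathrm{pInd}_\CI^{G_r}\CL_\phi[N_\phi]$ of \cite{INY25}.

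Over the very regular locus $G_{r,\vr}$ there is the finite \'etale cover
\[
\wt G_{r,\vr}=\{(g,hT_r)\in G_{r,\vr}\times G_r/T_r;\ h^{-1}gh\in T_r\},
\]
whose group is the Weyl group $W$ of $G_0$. Pull $\CL_\phi[d]$ back to it by $h^{-1}gh$, push forward to $G_{r,\vr}$, and let $\IC_\phi$ be the intermediate extension to $G_r$. It carries a natural Weil structure. Let $W_\phi$ be the stabilizer of $\CL_\phi$ in $W$.

\begin{theorem}\label{thm:perverse}
For all $p$ and $\phi$ we have $\bK_\phi\cong\IC_\phi$. This perverse sheaf is semisimple, and its endomorphism algebra has dimension $|W_\phi|$. In particular, it is simple if $W_\phi=1$.
\end{theorem}

\subsection{Trace of Frobenius}
Let $L(h)=h^{-1}F(h)$ be the Lang map of $G_r$. Put $\CI^\flat=(\CK^+\cap\ov U_r)(\CK\cap U_r)$ and $Z=L^{-1}(F\CI^\flat)$. The group $G_r^F\times T_r^F$ acts on $Z$ and on $L^{-1}(FU_r)$ by $h\mapsto ght$, which gives virtual characters
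\[
\CR_{T_r}^{G_r}(\phi)=H_c^*(Z,\Ql)[\phi],\qquad
R_{T_r,U_r}^{G_r}(\phi)=H_c^*(L^{-1}(FU_r),\Ql)[\phi].
\]
The second is Lusztig's deep level character. The first is the character of \cite{Nie24,INY25,Yu26} when $\phi$ has a Howe factorization, and that of \cite{LNYb} in general (see Remark \ref{rem:defs}). We write $\chi_\CF$ for the Frobenius trace of a Weil complex $\CF$.

\begin{theorem}\label{thm:main}
For all $p$, $q$, $T$, $B$ and $\phi$,
\[
\chi_{\IC_\phi}=(-1)^{\dim G_r}\,\CR_{T_r}^{G_r}(\phi).
\]
\end{theorem}

For good $p$ and large $q$ this is the comparison theorem of \cite{Yu26}. For $r=0$ it is the theorem of Lusztig and Shoji for tori, which our proof does not use.

Suppose that $T$ is elliptic. For $\alpha>0$ let $n_\pm(\alpha)$ be the least $i\ge1$ with $F^{\pm i}\alpha<0$. One calls $B$ \emph{convex} if $n_\pm(\alpha+\alpha')\le\max\{n_\pm(\alpha),n_\pm(\alpha')\}$ whenever $\alpha$, $\alpha'$ and $\alpha+\alpha'$ are positive roots. Convex Borel subgroups containing $T$ always exist \cite{NTY}. Combining Theorem \ref{thm:main} with \cite{LNYb} gives the following.

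\begin{corollary}\label{cor:convex}
If $T$ is elliptic and $B$ is convex, then $\chi_{\IC_\phi}=(-1)^{\dim G_r}R_{T_r,U_r}^{G_r}(\phi)$ for all $p$, $q$ and $\phi$.
\end{corollary}

\subsection{Non-convex Borel subgroups}
The hypothesis on $B$ in the corollary cannot be dropped.

\begin{theorem}\label{thm:counter}
There is an integer $l\ge1$ with the following property. Let $q$ be any prime power, $k=\BF_q((\varpi))$, and $k_l/k$ the unramified extension of degree $l$. Let $G=\Res_{k_l/k}\GL_{60}$, with its standard hyperspecial point, and let $r=1$. Then there are an elliptic $T$ and a Borel subgroup $B\supseteq T$ such that
\[
R_{T_1,U_1}^{G_1}(\phi)\ne\CR_{T_1}^{G_1}(\phi)
\]
for every $\phi$ of depth zero, and for every twist of such a $\phi$ by a character of the determinant.
\end{theorem}

Thus Lusztig's character depends on $B$ even for elliptic tori. This contradicts the level-lowering and independence statements of \cite[Theorems 5.2 and 6.2]{Ch24}, in the form recalled in \cite[\S2]{Nie24}, when they are read for all $B$. The same applies to \cite[Proposition 1.1]{Nie24} and to the comparisons with $R_{T_r,U_r}^{G_r}(\phi)$ deduced from it in \cite{INY25,Yu26}. The convex case is unaffected, and we use none of these statements. We have not tried to minimize the rank.

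\subsection{Outline}
After preliminaries in \S\ref{sec:pre}, we obtain $\CK$ in \S\ref{sec:groups} as the end of a chain of stabilizers, in the manner of Boyarchenko and Drinfeld's work on unipotent groups \cite{Bo10,BD14}. In \S\ref{sec:perverse} each step of the chain becomes a Fourier transform, which yields Theorem \ref{thm:perverse}. In \S\ref{sec:trace} we treat regular characters by a shortened form of the argument of \cite{Lu90,BC24,INY25}.

In \S\ref{sec:comparison} we deduce Theorem \ref{thm:main} over large extensions of $\BF_q$ and descend by congruences. Geck \cite{Ge20} derived such congruences for Green functions from the Lusztig--Shoji theorem; we argue in the opposite direction. For restriction of scalars in Deligne--Lusztig theory, see Digne \cite{Di99}. Theorem \ref{thm:counter} is proved in \S\ref{sec:counter}.

\section{Preliminaries}\label{sec:pre}

\subsection{}
All varieties and groups are perfections of finite type ones over $\ov\BF_q$, and smooth means perfectly smooth; see \cite[Appendix A]{Zhu}. We have $T_r=S\times T_{0+:r}$, where $S$ is a maximal torus of $G_r$ with centralizer $T_r$, and $W=N_{G_r}(S)/T_r$. An element of $G_r$ is very regular if its semisimple part is conjugate to some $s\in S$ with $\alpha(s)\ne1$ for all $\alpha\in\Phi$. For such $s$ the connected centralizer is $T_r$.

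Fix $n_0$ such that $T$ splits over the unramified extension of degree $n_0$. \emph{The letter $N$ always denotes a positive multiple of $n_0$.} We write $J(N)=J^{F^N}$, and $\phi_N=\phi\circ\Nm$ for the trace of $F^N$ on $\CL_\phi$. We take $n_0$ so large that every root $\alpha$ is nontrivial on $S(N)$, and every root other than $\pm\alpha$ is nontrivial on $S(N)\cap\ker\alpha$.

Choose parametrizations $u_{\pm\alpha}$ of $G^{\pm\alpha}$ coming from $\mathrm{SL}_2$ and defined over that extension. The depths of $u_\alpha(x)$ and $u_{-\alpha}(y)$ add up to the valuation of $xy$. When it is positive, a matrix computation gives
\begin{equation}\label{eq:sl2}
[u_\alpha(x),u_{-\alpha}(y)]\in G^{-\alpha}\,\alpha^\vee(1+xy+x^2y^2)\,G^\alpha .
\end{equation}

\subsection{}\label{ss:subgroups}
Let $J\subseteq G_r$ be a closed subgroup normalized by $S$, and put $J^\alpha=J\cap G_r^\alpha$. If $J$ is connected, it is generated by $J\cap T_r$ and the $J^\alpha$. If it is also solvable, it is their product as a variety, in any order \cite[\S\S2.1, 3.3]{CGP}. If $J$ lies in a connected solvable group containing $S$, then $J=J^\circ(J\cap T_r)$, by conjugacy of the maximal tori of $SJ^\circ$. In that case $J$ is connected as soon as $J\cap T_r$ is.

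Let $\beta\colon\ov U_rT_rU_r\to T_r$ be the projection. For $J$ connected, solvable and $F^{n_0}$-stable, put $\CL_J=(\beta|_J)^*\CL_\phi$ and $\phi_J=\phi_N\circ\beta$ on $J(N)$. We say that \emph{$\phi$ extends to $J$} if, for every $N$, some character of $J(N)$ equals $\phi_N$ on $(J\cap T_r)(N)$ and is trivial on all $J^\alpha(N)$. That character is then $\phi_J$, and $\CL_J$ is multiplicative by Chebotarev's theorem. Likewise, $g$ fixes $\CL_J$ if and only if it fixes $\phi_J$ for all $N$ with $g\in G_r(N)$.

\subsection{}\label{ss:serre}
Let $\AS$ be a nontrivial Artin--Schreier sheaf on $\mathbb G_a$. Let $A'\subseteq A$ be connected unipotent normal subgroups of a connected group $H$, such that $V=A/A'$ is a vector group. Let $\CE$ be a multiplicative local system on $A$ whose restriction to $A'$ is $H$-invariant. The Serre dual of $V$ is represented by $V^*$ \cite[Appendix A]{Bo10}. Hence there is a unique morphism $f\colon H\to V^*$ with
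\begin{equation}\label{eq:serre}
\CE(h^{-1}ah)\cong\CE(a)\otimes\AS(\langle f(h),\bar a\rangle)\qquad\text{on }H\times A,
\end{equation}
where the arguments indicate pull-backs. In particular the stabilizer $f^{-1}(0)$ of $\CE$ is closed.

\subsection{}
For an automorphism $x$ of finite order of a variety $X$, let $\Lef(x,X)$ be its trace on $H_c^*(X,\Ql)$, and put $\eu(X)=\Lef(1,X)$. If $x_u$ and $x_s$ are the $p$-part and the $p'$-part of $x$, then
\begin{equation}\label{eq:DL}
\Lef(x,X)=\Lef(x_u,X^{x_s})
\end{equation}
by \cite[Theorem 3.2]{DL76}. We abbreviate $\CR(\phi)=\CR_{T_r}^{G_r}(\phi)$ and $\chi_\phi=(-1)^d\chi_{\IC_\phi}$. Thus
\begin{equation}\label{eq:R}
\CR(\phi)(g)=|T_r^F|^{-1}\sum_{t\in T_r^F}\phi(t)^{-1}\Lef((g,t),Z).
\end{equation}

\section{Iwahori-like subgroups for all primes}\label{sec:groups}

Let $t_1>\dots>t_c$ be the jumps of the Moy--Prasad filtration in $(0,r]$, and let $t_0=r+1$. For $0\le i\le c$ define two subgroups:
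\begin{itemize}
\item $A_i$ is generated by $T_{t_i:r}$ and the elements of the $G_r^\alpha$ whose depth $\delta$ satisfies $\delta\ge t_i$ and $\delta>r_\alpha/2$;
\item $H_i$ is generated by $T_r$ and the elements of the $G_r^\alpha$ whose depth $\delta$ satisfies $\delta\ge r_\alpha/2$ or $\delta>r_\alpha-t_i$.
\end{itemize}
If $\delta$ occurs as a depth in $G^\alpha$, then $r_\alpha-\delta$ occurs in $G^{-\alpha}$. It follows that $(H_0,A_0)=(G_r,1)$ and $(H_c,A_c)=(\CK,\CK^+)$. Put $M_i=H_i\cap G_{t_i:r}$. The groups $A_i$ also appear in \cite[\S4]{LNYb}, where they are studied through commutator relations in rank two. We need only \eqref{eq:sl2}.

\begin{proposition}\label{prop:chain}
The following hold for $0\le i\le c$.
\begin{enumerate}
\item[(a)] The groups $A_i$ and $H_i$ meet $T_r$ and the $G_r^\alpha$ exactly in the generators listed above. The character $\phi$ extends to $A_i$, and $H_i$ normalizes $(A_i,\CL_{A_i})$.
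\item[(b)] The group $M_i/A_i$ is commutative, and is the product of the images $V_\alpha$ of the $M_i^\alpha$. On $F^N$-fixed points, the pairing $\omega(x,y)=\phi_{A_i}([x,y])$ is perfect between $V_\alpha$ and $V_{-\alpha}$, and trivial between all other pairs.
\item[(c)] Let $i\ge1$. Every $g\in G_r$ that normalizes $H_{i-1}$ and $(A_{i-1},\CL_{A_{i-1}})$ also normalizes $A_i$. The quotient $A_i/A_{i-1}$ is a vector group, and $H_i$ is the identity component of the stabilizer of $\CL_{A_i}$ in $H_{i-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The case $i=0$ is trivial. Let $i\ge1$, and let $H',A',M'$ be the groups of index $i-1$. Put $M=H'\cap G_{t_i:r}$, which is connected by \S\ref{ss:subgroups}. If $t_i\le\delta<r_\alpha/2$, then $r_\alpha-\delta$ is a jump larger than $t_i$, so $\delta\le r_\alpha-t_{i-1}$. Therefore $M^\alpha$ consists of the elements of depth at least $\delta_\alpha:=\max\{t_i,r_\alpha/2\}$, and $A'^\alpha$ consists of those of depth greater than $\delta_\alpha$. In the steps below we work with $F^N$-fixed points, for every $N$.

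\emph{Step 1: $M/A'$ is commutative.} Filter $M'/A'$ by depth. By (b) for $i-1$, the pairing $\omega$ is nondegenerate on each term of the filtration. The group $M$ preserves $\omega$ and the filtration, and acts trivially on the graded pieces. Taking orthogonal complements splits the filtration $M$-equivariantly. Hence $[M,M']\subseteq A'$. Modulo $\ker\phi_{A'}$ the group $A'$ is central, so the three subgroups lemma gives $[[M,M],M']\subseteq\ker\phi_{A'}$. Since $[M,M]\subseteq M'$ and $\omega$ is nondegenerate, $[M,M]\subseteq A'$.

\emph{Step 2: the radical.} The group $M/A'$ is the product of $T_{t_i:r}/T_{t_{i-1}:r}$ and of at most one line, of depth $\delta_\alpha$, for each root $\alpha$. The pairing $\phi_{A'}([x,y])$ on it is $S(N)$-invariant, and $T_r$ and the root groups are commutative. So only lines of opposite roots can pair nontrivially. By \eqref{eq:sl2}, their pairing is $\phi_N(\alpha^\vee(1+xy+x^2y^2))$, where $xy$ has valuation at least $2\delta_\alpha$. This is trivial if $\delta_\alpha>r_\alpha/2$, and perfect if $\delta_\alpha=r_\alpha/2$.

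The radical is thus the product of the torus factor and the lines with $\delta_\alpha>r_\alpha/2$. It is a vector group, and its preimage in $M$ is $A_i$, with the asserted intersections. This description of $A_i$ involves only $H'$, $A'$, $\CL_{A'}$ and the normal subgroup $G_{t_i:r}$ of $G_r$. That proves the first assertion of (c). We also obtain (b) for $M/A_i$.

\emph{Step 3: $\phi$ extends to $A_i$.} By Step 2, $\bar A=A_i(N)/\ker\phi_{A'}$ is an abelian $p$-group. The $p'$-group $S(N)$ acts on it, so $\bar A=\bar A^{S(N)}\times[\bar A,S(N)]$. The root subgroups map into the second factor. Hence $T_{t_i:r}(N)$ maps onto the first, with kernel contained in $\ker\phi_N$. Take $\phi_N$ on the first factor and the trivial character on the second.

\emph{Step 4: the stabilizer.} The stabilizer of $\CL_{A_i}$ in $H'$ is closed by \S\ref{ss:serre}, and it contains $T_r$. Let $u=u_\alpha(x)\in H'(N)$ have depth $\delta$, and consider the character $a\mapsto\phi_{A_i}([u,a])$ of $A_i(N)$. It is invariant under $S(N)\cap\ker\alpha$, so it is trivial on the root subgroups for roots other than $\pm\alpha$. It is trivial on $A_i^\alpha$ and on $T_{t_i:r}$, because there $[u,a]\in A_i^\alpha$. By \eqref{eq:sl2}, it is nontrivial on $A_i^{-\alpha}$ exactly when that group has elements of depth $r_\alpha-\delta$, that is, when $r_\alpha-\delta\ge t_i$ and $\delta<r_\alpha/2$.

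So the stabilizer meets $G_r^\alpha$ in the listed generators of $H_i$. By \S\ref{ss:subgroups}, its identity component is $H_i$. Finally $M\subseteq H_i\subseteq H'$, whence $M_i=M$.
\end{proof}

By the proposition, $\CI=\CK^+(\CK\cap B_r)$ is a connected solvable group. The character $\phi$ extends to $\CK\cap B_r$, this group fixes $\phi_{\CK^+}$, and the two characters agree on the intersection. Hence $\phi$ extends to $\CI$.

Put $M=M_c=\CK\cap G_{0+:r}$. The group $\CK/M\subseteq G_0$ contains $S$. Its set of roots is symmetric, so it is reductive. Therefore $\CQ=M\CI$ is a Borel subgroup of $\CK$.

\begin{proposition}\label{prop:mackey}
Let $g\in G_r$. If $\CL_\CI$ and ${}^g\CL_\CI$ are isomorphic on $(\CI\cap{}^g\CI)^\circ$, then $g\in\CI w\CI$ for some $w\in W_\phi$.
\end{proposition}

\begin{proof}
Suppose $g$ normalizes $H_{i-1}$ and $(A_{i-1},\CL_{A_{i-1}})$. By Proposition \ref{prop:chain}(c) it normalizes $A_i$, which then lies in $(\CI\cap{}^g\CI)^\circ$. So $g$ fixes $\CL_{A_i}$ and normalizes $H_i$. By induction, $g$ normalizes $\CK$ and $(\CK^+,\CL_{\CK^+})$.

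The Borel subgroups $\CQ$ and ${}^g\CQ$ of $\CK$ share a maximal torus. Hence $g\in\CQ n\CQ$ for some $n\in N_{G_r}(S)$, which also normalizes $\CK$ and $(\CK^+,\CL_{\CK^+})$. The hypothesis depends only on $\CI g\CI$, so we may assume that $g=vn$ with $v\in M$. Note that ${}^n\CI=\CK^+(\CK\cap{}^nB_r)$. We may therefore also assume that the image $\bar v\in M/\CK^+$ has components only at roots that are negative for both $B$ and ${}^nB$.

Let $D\subseteq M$ be the preimage of the product of the $V_\alpha$ with $\alpha$ positive for both. It is connected and normal in $M$, so it lies in $(\CI\cap{}^g\CI)^\circ$. Both $\CL_\CI$ and ${}^n\CL_\CI$ restrict to $\CL_D$, as they agree on $\CK^+$ and are trivial on root subgroups. Hence $v$ fixes $\CL_D$, that is, $\omega(v,D)=1$. By Proposition \ref{prop:chain}(b), $\bar v=1$. Thus $g\in\CI n$, and restriction to $T_r$ shows that $n$ fixes $\CL_\phi$.
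\end{proof}

\section{Perversity}\label{sec:perverse}

For connected groups $J\subseteq H$, let $\pi\colon\wt H=\{(g,hJ);\ h^{-1}gh\in J\}\to H$ be the projection. An object $\CF\in D_J(J)$ defines an object $\wt\CF$ on $\wt H$ by evaluation at $h^{-1}gh$. Put $\ind_{J!}^H\CF=\pi_!\wt\CF$ and $\ind_{J*}^H\CF=\pi_*\wt\CF$. These are the direct images along the map $[J/J]\to[H/H]$ of adjoint quotients, so they are transitive.

Let $A\subseteq J$ be connected and normal in $H$, and let $\CE$ be a $J$-invariant multiplicative local system on $A$. Call $\CF$ \emph{$(A,\CE)$-equivariant} if its pull-back under the multiplication $J\times A\to J$ is isomorphic to $\CF\boxtimes\CE$ in $D_J(J\times A)$. Base change along the multiplication $m\colon H\times A\to H$ turns $\pi$ into $\pi\times\mathrm{id}\colon\wt H\times A\to H\times A$. For $(A,\CE)$-equivariant $\CF$, it turns $\wt\CF$ into
\begin{equation}\label{eq:basechange}
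\wt\CF(g,hJ)\otimes\CE(h^{-1}ah).
\end{equation}
In particular, if $\CE$ is $H$-invariant, then $\ind_{J!}^H\CF$ is again $(A,\CE)$-equivariant.

\begin{lemma}\label{lem:clean}
Let $H,A,A',\CE$ be as in \S\ref{ss:serre}. Let $J$ be the identity component of the stabilizer of $\CE$, and assume that it contains a maximal torus of $H$. Then $\ind_{J!}^H\CF\to\ind_{J*}^H\CF$ is an isomorphism for every $(A,\CE)$-equivariant $\CF$.
\end{lemma}

\begin{proof}
The group $H$ acts on the affine space $V^*$ of extensions of $\CE|_{A'}$ to $A$, and the map $f$ of \eqref{eq:serre} is the orbit map of $\CE$. Choose a Borel subgroup of $H$ having a maximal torus in $J$. The orbit of $\CE$ under this Borel subgroup is an orbit of its unipotent radical, so it is closed by the Kostant--Rosenlicht theorem. As the flag variety of $H$ is complete, the $H$-orbit is closed as well.

Hence $f\colon H/J\to V^*$ is finite, and so is $(\pi,f)\colon\wt H\to H\times V^*$. Put $\mathcal G=(\pi,f)_*\wt\CF$, and apply $m^*$ to the morphism in the statement. By \eqref{eq:basechange}, \eqref{eq:serre} and smooth base change, the result is, up to a shift and a twist by $\CE$, the pull-back along $H\times A\to H\times V$ of
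\[
\mathrm{FT}_!(\mathcal G)\longrightarrow\mathrm{FT}_*(\mathcal G).
\]
Here $\mathrm{FT}$ is the Fourier--Deligne transform over $H$. This morphism is invertible \cite[Th\'eor\`eme 1.3.1.1]{La87}, and $m$ is surjective.
\end{proof}

\begin{proposition}\label{prop:clean}
The morphism $\ind_{\CI!}^{G_r}\CL_\CI\to\ind_{\CI*}^{G_r}\CL_\CI$ is an isomorphism.
\end{proposition}

\begin{proof}
We induce along $\CI\subseteq\CQ\subseteq\CK=H_c\subseteq\dots\subseteq H_0=G_r$. For the first step, apply Lemma \ref{lem:clean} with $H=\CQ$, $A=\CI\cap M$, $A'=\CK^+$ and $\CE=\CL_A$. The stabilizer is $\CI$ by Proposition \ref{prop:chain}(b). In the second step $\pi$ is proper. The complex $\ind_{\CI!}^{H_i}\CL_\CI$ is $(A_i,\CL_{A_i})$-equivariant by the remark after \eqref{eq:basechange}. So by Proposition \ref{prop:chain}(c), the lemma applies to $H_i\subseteq H_{i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perverse}]
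The source $\wt G_r$ of $\pi$ is smooth of dimension $d$. By Proposition \ref{prop:clean}, $\bK_\phi$ is pure over $\BF_{q^{n_0}}$ and has Verdier dual $\bK_{\phi^{-1}}$. Thus $\bK_\phi$ is a direct sum of shifted simple perverse sheaves \cite[5.3.8, 5.4.5]{BBD}.

Since $\CI$ is connected and solvable, each of its very regular elements can be conjugated into $T_r$ by an element of $\CI$ that is unique modulo $T_r$. Hence $\pi^{-1}(G_{r,\vr})\cong\wt G_{r,\vr}$, as in \cite[\S5]{INY25}, and $\IC_\phi$ is a direct summand of $\bK_\phi$. Pulling back to the $W$-cover shows that $\dim\End(\IC_\phi)\ge|W_\phi|$. It therefore suffices to prove $\dim\End(\bK_\phi)\le|W_\phi|$.

By duality and the K\"unneth formula, $\End(\bK_\phi)$ is dual to
\[
H_c^{2d}\bigl(\wt G_r\times_{G_r}\wt G_r,\ \wt\CL_\CI\boxtimes\wt\CL_\CI^{-1}\bigr).
\]
Project to $(G_r/\CI)^2$. The fibre over $(\CI,g\CI)$ is $\CI\cap{}^g\CI$, with the multiplicative local system $\CL_\CI\otimes{}^g\CL_\CI^{-1}$. Its compactly supported cohomology vanishes unless this local system is trivial on the identity component. By Proposition \ref{prop:mackey}, only the $G_r$-orbits of the points $(\CI,w\CI)$ with $w\in W_\phi$ contribute. The group $J=\CI\cap{}^w\CI$ is connected by \S\ref{ss:subgroups}. The preimage of such an orbit is $G_r\times^JJ$, which is irreducible of dimension $d$, so it contributes at most one dimension.
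\end{proof}

\section{Trace of Frobenius}\label{sec:trace}

Put $\CI_j=F^j\CI$, and let $\beta_j=F^j\beta F^{-j}\colon\CI_j\to T_r$. Consider the variety
\[
Y_N=\{(g,h_0,\dots,h_N);\ h_N=gh_0,\ a_j:=h_{j-1}^{-1}h_j\in\CI_j\text{ for }1\le j\le N\}\cong G_r\times\CI_1\times\dots\times\CI_N.
\]
Let $\rho\colon Y_N\to G_r$ be the map to $g=h_0a_1\cdots a_Nh_0^{-1}$. Put $b=\prod_j\beta_j(a_j)\colon Y_N\to T_r$ and $\CM_N=\rho_!b^*\CL_\phi$. The bijective endomorphism
\[
F_Y(g,h_0,\dots,h_N)=(F(g),F(g^{-1}h_{N-1}),F(h_0),\dots,F(h_{N-1}))
\]
satisfies $\rho F_Y=F\rho$ and $bF_Y=Fb$. It therefore makes $\CM_N$ a Weil complex.

\begin{lemma}\label{lem:span}
The function $\CR(\phi)$ is a linear combination of the functions $\chi_{\CM_N}$.
\end{lemma}

\begin{proof}
Let $g\in G_r^F$. On $\rho^{-1}(g)$, the map $F_Y$ is a Frobenius map, being the restriction of $F$ composed with a commuting automorphism of finite order of $G_r^N$. Its fixed points are given by $h_j=F^j(h)$, where $F^N(h)=gh$ and $L(h)\in F\CI$. At such a point $b=\Nm\beta_1(L(h))$.

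The multiplication $Z\times T_r\to L^{-1}(F\CI)$ is a $T_r^F$-torsor, and $\beta_1(L(z\tau))=L(\tau)$. The element $h=z\tau$ satisfies $F^N(h)=gh$ if and only if $F^N(z)=gzt$, where $t=\tau F^N(\tau)^{-1}$. In that case $t=b^{-1}\in T_r^F$. Each $t$ arises from $|T_r(N)|$ elements $\tau$. The trace formula now gives
\[
\frac{\chi_{\CM_N}(g)}{|T_r(N)|}=\frac1{|T_r^F|}\sum_{t\in T_r^F}\phi(t)^{-1}\,\#\{z\in Z;\ F^N(z)=gzt\}.
\]
Apply the trace formula on $Z$, and decompose its cohomology into generalized eigenspaces of $F^{n_0}$. The right side becomes a finite sum $\sum_\lambda\lambda^{N/n_0}c_\lambda(g)$, with distinct nonzero $\lambda$ and with $\sum_\lambda c_\lambda=\CR(\phi)$ by \eqref{eq:R}. By Vandermonde's determinant, each $c_\lambda$ is a linear combination of the $\chi_{\CM_N}$.
\end{proof}

\begin{proposition}\label{prop:regular}
If $W_\phi=1$, then $\CR(\phi)$ is a scalar multiple of $\chi_\phi$.
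\end{proposition}

\begin{proof}
Let $\mathcal C$ be the $!$-convolution on $G_r$ of the $\beta_j^*\CL_\phi$ for $0\le j\le N$. Since $\CI_0=\CI_N=\CI$, it is $(\CI,\CL_\CI)$-equivariant under both left and right translation. If its stalk at $g$ is nonzero, then $\CL_\CI$ and ${}^g\CL_\CI$ agree on $(\CI\cap{}^g\CI)^\circ$. By Proposition \ref{prop:mackey}, $\mathcal C$ is supported on $\CI$. Its cohomology sheaves are then direct sums of copies of $\CL_\CI$.

Let $\mathcal C'$ be the $!$-direct image of $\Ql\boxtimes\mathcal C$ under $(h,a)\mapsto hah^{-1}$. On $G_r\times\CI$ this map is $\pi$ composed with a torsor under the connected group $\CI$. So $\mathcal C'$ is an iterated extension of shifts of $\bK_\phi$. On the other hand, the substitution $(h,a_N)\mapsto(ha_0,a_Na_0)$ shows that $\mathcal C'\cong\CM_N\otimes R\Gamma_c(\CI,\Ql)$.

By Theorem \ref{thm:perverse}, every perverse composition factor of $\CM_N$ is thus isomorphic to the simple sheaf $\IC_\phi$. Passing to perverse cohomology and socle filtrations, we see that $\chi_{\CM_N}$ is a multiple of $\chi_\phi$. Now use Lemma \ref{lem:span}.
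\end{proof}

\begin{lemma}\label{lem:vreg}
If $\gamma\in S^F$ is very regular, then $\CR(\phi)(\gamma)=\chi_\phi(\gamma)=\sum_{w\in W^F}\phi(w^{-1}\gamma w)$.
\end{lemma}

\begin{proof}
For $\chi_\phi$ this is the definition. A point $h\in Z$ fixed by $(\gamma,t_s)$ satisfies $h^{-1}\gamma h\in S$, so it normalizes $S$. Then $L(h)\in N_{G_r}(S)\cap F\CI^\flat=\{1\}$. By \eqref{eq:DL}, $\Lef((\gamma,t),Z)$ is the number of $h\in N_{G_r}(S)^F$ with $\gamma ht=h$. Insert this in \eqref{eq:R}.
\end{proof}

\section{Comparison with deep level Deligne--Lusztig characters}\label{sec:comparison}

\subsection{}
We use the uncertainty principle for a finite abelian group $\Gamma$ (cf.\ \cite{DS89}). A nonzero linear combination $f$ of at most $\kappa$ characters is nonzero on at least $|\Gamma|/\kappa$ elements. Indeed, over $\mathbb C$, the Cauchy--Schwarz inequality bounds $\max|f|^2$ by $\kappa$ times the mean of $|f|^2$.

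\begin{proposition}\label{prop:large}
Suppose that $|W^F|\le\kappa$ and that each $W$-orbit in $S$ has at most $\kappa$ points in $S^F$. Suppose also that the following proportions are both less than $1/\kappa$:
\begin{itemize}
\item that of the elements of $S^F$ that are not very regular;
\item that of the characters of $S^F$ whose local system has a nontrivial stabilizer in $W$.
\end{itemize}
Then $\CR(\phi)=\chi_\phi$ for every $\phi$.
\end{proposition}

\begin{proof}
If $W_\phi=1$, the uncertainty principle gives a very regular $\gamma\in S^F$ at which the sum in Lemma \ref{lem:vreg} is nonzero. The scalar in Proposition \ref{prop:regular} is therefore $1$.

In general, fix $g\in G_r^F$, and let $\theta$ run over the characters of $S^F=T_r^F/T_{0+:r}^F$. The integers $r_\alpha$, and hence $Z$, are the same for all $\phi\theta$. Let $O\subseteq S$ be the $W$-orbit consisting of the conjugates of $g_s$. We claim that $\CR(\phi\theta)(g)$ and $\chi_{\phi\theta}(g)$, as functions of $\theta$, are linear combinations of the functions $\theta\mapsto\theta(s)$ with $s\in O\cap S^F$.

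For the first this follows from \eqref{eq:DL} and \eqref{eq:R}, since $(g_s,t_s)$ has no fixed point unless $t_s^{-1}\in O$. For the second, form the finite map $\nu\colon G_r\times_{S/W}S\to G_r$, using the adjoint quotient $G_r\to G_0\to S/W$. The cover $\wt G_{r,\vr}$ maps finitely to $\nu^{-1}(G_{r,\vr})$ by $(g,hT_r)\mapsto(g,h^{-1}g_sh)$. Push the pull-back of $\CL_\phi[d]$ forward along this map, and let $\mathcal P$ be its intermediate extension. Intermediate extension commutes with finite direct images and with twists by local systems. So, as Weil sheaves,
\[
\IC_{\phi\theta}\cong\nu_*(\mathcal P\otimes\mathrm{pr}_S^*\CL_\theta).
\]
Since $\nu^{-1}(g)=O$, the claim follows.

The difference $\CR(\phi\theta)(g)-\chi_{\phi\theta}(g)$ vanishes whenever $W_{\phi\theta}=1$. It is therefore nonzero for a proportion less than $1/\kappa$ of the $\theta$. By the uncertainty principle it vanishes identically.
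\end{proof}

\subsection{}
We now descend to an arbitrary $q$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $g\in G_r^F$. Write $\chi_\phi(g)=\sum_i\epsilon_i\lambda_i$, where $\epsilon_i=\pm1$ and the $\lambda_i$ are the Frobenius eigenvalues on the stalk of $\IC_\phi[-d]$ at $g$. The isomorphism of Theorem \ref{thm:perverse} is compatible with $F^{n_0}$. So the $\lambda_i^{n_0}$ are eigenvalues on $H_c^*(\pi^{-1}(g),\wt\CL_\CI)$, and the $\lambda_i$ are algebraic. Let $E$ be a number field containing them and the roots of unity of order $p|G_r^F|$.

Let $m$ be a large prime that splits completely in $E$. Then $m\equiv1\pmod{p|G_r^F|}$, and the $\lambda_i$ are integral at $m$. Congruences below are modulo a fixed prime of $\ov\BQ$ above $m$.

Let $G'$ be the restriction of scalars of $G$ from the unramified extension of degree $m$. Thus $G_r'=G_r^m$, with Frobenius
\[
F'(x_1,\dots,x_m)=(Fx_m,Fx_1,\dots,Fx_{m-1}).
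\]
Take the torus $T^m$, the Borel subgroup $B^m$ and the character $\phi'(t_1,\dots,t_m)=\phi(t_1\cdots t_m)$. Then $\CL_{\phi'}=\CL_\phi^{\boxtimes m}$ and $\CI'=\CI^m$. We embed $G_r$ diagonally in $G'_r$.

The first projection identifies $(S^m)^{F'}$ with $S^{F^m}$, and $(W^m)^{F'}$ with $W^{F^m}$. So the first two conditions of Proposition \ref{prop:large} hold for $G'$ with $\kappa=|W|$. The exceptional elements and characters are $F^m$-fixed points of proper closed subsets of $S$ and of its dual torus, and these subsets do not depend on $m$. Their proportions therefore tend to $0$. For large $m$ we conclude that $\CR(\phi')=\chi_{\phi'}$. Since $\IC_{\phi'}=\IC_\phi^{\boxtimes m}$, with $F'$ permuting the factors cyclically,
\begin{equation}\label{eq:cong}
\CR(\phi')(g)=\chi_{\phi'}(g)=\sum_i\epsilon_i\lambda_i^m\equiv\chi_\phi(g).
\end{equation}

Let $Z'$ be the variety defining $\CR(\phi')$. The cyclic shift $\sigma$ acts on $Z'$ with fixed locus $Z$. It has order $m$, commutes with $g$ and fixes $\phi'$. Hence, with $\Gamma=(T_r^m)^{F'}$,
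\[
\CR(\phi')(g)\equiv\tr(g\sigma,H_c^*(Z',\Ql)[\phi'])=|\Gamma|^{-1}\sum_{t\in\Gamma}\phi'(t)^{-1}\Lef((g,t)\sigma,Z').
\]
The summand depends only on the class of $t$ in $\Gamma/(\sigma-1)\Gamma$. By Lang's theorem, the norm identifies this quotient with $T_r^F$. On the diagonal $T_r^F$ the norm is $t\mapsto t^m=t$. So we may average over $t\in T_r^F$ instead, and there $\phi'(t)=\phi(t)$.

For such $t$, the order of $(g,t)$ is prime to $m$. The $p'$-part of $(g,t)\sigma$ is $(g_s,t_s)\sigma$, and its fixed locus is $Z^{(g_s,t_s)}$. Two applications of \eqref{eq:DL} give $\Lef((g,t)\sigma,Z')=\Lef((g,t),Z)$. Therefore $\CR(\phi')(g)\equiv\CR(\phi)(g)$.

Together with \eqref{eq:cong}, this shows that the element $\CR(\phi)(g)-\chi_\phi(g)$ of $E$ is divisible by infinitely many primes. Hence it is zero.
\end{proof}

\begin{remark}\label{rem:defs}
Let $T'\subseteq T_{0+:r}$ be connected and $F$-stable. Then $Z\times T'\to L^{-1}(F(T'\CI^\flat))$ is a pull-back of the Lang cover of $T'$, and $T'$ is an affine space. So $\CR(\phi)$ may be computed on $L^{-1}(F(T'\CI^\flat))$, with coefficients in the local system defined by $\phi|_{T'^F}$. For $T'=T_{0+:r}$ this is the construction of \cite{LNYb}. If $\phi$ has a Howe factorization, take for $T'$ the group $T_{\phi,r}$ of \cite{INY25}. The coefficients are then trivial, and we recover the definition used there.
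\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
Let $T$ be elliptic and $B$ convex. It is proved in \cite[\S4]{LNYb}, for all $p$ and $\phi$, that $R\Gamma_c(L^{-1}(FU_r),\Ql)[\phi]$ agrees up to an even shift with the complex of Remark \ref{rem:defs} for $T'=T_{0+:r}$. So $R_{T_r,U_r}^{G_r}(\phi)=\CR(\phi)$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}

\subsection{}
Let $n=60$, and let $e\in\mathfrak{gl}_n(\BF_p)$ be nilpotent with three Jordan blocks of size $20$. Let $\CB_e$ be the variety of $e$-stable complete flags. The \emph{image} of a word $\bi=(i_1,\dots,i_j)$ is the product $s_{i_1}\cdots s_{i_j}$ of simple reflections in $S_n$. For a power $Q$ of $p$, with Frobenius $F_Q$, let $X_{\bi,Q}$ be the variety of sequences $(y_0,\dots,y_j)$ in $\CB_e$ such that $y_{a-1},y_a$ are in relative position $s_{i_a}$ for all $a$, and $y_j=F_Q(y_0)$.

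\begin{proposition}\label{prop:word}
There is an integer $l$ such that, for every prime power $Q$, some word $\bi$ of length at most $l$ has an $n$-cycle as its image and satisfies $\eu(X_{\bi,Q})\ne0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:counter}, given Proposition \ref{prop:word}]
Take $Q=q^l$ and such a word $\bi$. We have $G_0=\GL_n^l$, with $F$ permuting the factors cyclically, and $G_1=\fg\rtimes G_0$ with $\fg=\operatorname{Lie}G_0$. Embed $e$ diagonally in $\fg^F$. For an $F$-stable maximal torus $T_0$ in a Borel subgroup $B_0=T_0U_0$, with Lie algebras $\mathfrak t,\mathfrak b,\mathfrak u$, put
\[
\wt X=\{h\in G_0;\ L(h)\in FU_0\},\qquad \wt X_e=\{h\in\wt X;\ e\in\Ad(h)F\mathfrak u\}.
\]
As $e$ is rational, the last condition says that the flag $hB_0$ is $e$-stable.

Pad $\bi$ with identity elements to length $l$. It then prescribes a relative position for $(B_0,FB_0)$, and we choose $(T_0,B_0)$ accordingly. Applying suitable powers of Frobenius to the $l$ components identifies the image of $\wt X_e$ in $G_0/B_0$ with $X_{\bi,Q}$. The map $\wt X_e/T_0^F\to X_{\bi,Q}$ is a bundle of affine spaces. The torus $T_0$ is elliptic, because the image of $\bi$ is an $n$-cycle. Let $T$ and $B$ be the base changes of $T_0$ and $B_0$.

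Let $\phi$ have depth zero. We have
\[
L^{-1}(FU_1)=\{(1+\varpi Y)h;\ h\in\wt X,\ F(Y)-Y\in\Ad(h)F\mathfrak u\}.
\]
Since $\phi$ is trivial on $\mathfrak t^F$, we may replace $\mathfrak u$ by $\mathfrak b$ at the cost of an even shift, as in Remark \ref{rem:defs}. The resulting variety is a $\fg^F$-torsor over the vector bundle on $\wt X$ with fibres $\Ad(h)F\mathfrak b$.

Let $\psi_e$ be the nontrivial character of $\fg^F$ defined by $e$ and the trace form. It corresponds to the Artin--Schreier sheaf of the linear form $\tr(e\,\cdot)$ on this bundle. The form vanishes on the fibre over $h$ exactly when $h\in\wt X_e$. Hence the $\psi_e$-part of the cohomology is that of $\wt X_e$, up to an even shift. The $p'$-group $T_0^F$ acts freely on $\wt X_e$. By \eqref{eq:DL}, the $\psi_e$-part of $R_{T_1,U_1}^{G_1}(\phi)$ has virtual dimension
\[
\eu(\wt X_e/T_0^F)=\eu(X_{\bi,Q})\ne0.
\]

On the other hand, $\CI$ is the preimage of $B_0$, so $\bK_\phi$ is a pull-back from $G_0$. By Theorem \ref{thm:main}, $\CR(\phi)$ is trivial on $\fg^F$. Finally, $\det$ takes $F$-fixed values on both $Z$ and $L^{-1}(FU_1)$. So twisting $\phi$ by a character of the determinant twists both virtual characters by it.
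\end{proof}

\begin{remark}
For individual cohomology groups the phenomenon is already visible in $\GL_6$. Let $F$ permute a basis by $b_1\mapsto b_3\mapsto b_2\mapsto b_5\mapsto b_4\mapsto b_6\mapsto b_1$, and let $FU_0$ be upper unitriangular. Both $\xi=(b_1+b_3)\otimes(b_4^*+b_5^*)$ and $F\xi=(b_3+b_2)\otimes(b_6^*+b_4^*)$ lie in the $FU_0$-orbit of $b_3\otimes b_4^*$. By Lang's theorem, $e=\Ad(h)\xi$ is rational for some $h\in\wt X$. Then $\wt X_e\neq\emptyset$, so $\fg^F$ acts nontrivially on some $H_c^i(L^{-1}(FU_1),\Ql)[1]$.
\end{remark}

\subsection{Walks}
It remains to prove Proposition \ref{prop:word}. Let $\BF$ be a finite field with $\sq$ elements. A point of $\CB_e(\BF)$ is a chain of lattices
\[
\BF[[y]]^3=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_n=y^{-20}\Lambda_0
\]
with steps of length one, where $e$ acts as $y$. Equivalently, it is a \emph{walk} $(v_0,\dots,v_n)$ along edges of the building of $\mathrm{PGL}_3(\BF((y)))$, with $v_i$ of type $i$ modulo $3$, and with $v_0=v_n=o$ the base vertex.

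Let $\CA$ be the free algebra over $\BQ[\sq^{\pm1}]$ on $\sT_1,\dots,\sT_{n-1}$, where $\sq$ is now viewed as a variable. For every $\BF$, it acts on the right on $\BQ[\CB_e(\BF)]$, with $\sq$ acting as $|\BF|$. The generator $\sT_i$ sends a walk to the sum of the walks that differ from it exactly at $v_i$. For $w\in S_n$, let $\CA_w$ be the sum of $(\sq-1)\CA$ and the span of the words with image $w$. Then $\CA_w\CA_{w'}\subseteq\CA_{ww'}$. All elements of $\CA$ chosen below are independent of $\BF$.

The equality $v_i=v_{i+3}$ holds if and only if $e$ vanishes on $\Lambda_{i+3}/\Lambda_i$. The projector onto the walks with this property is given by
\[
\sT_{i+1}\sT_{i+2}\sT_{i+1}\,\sT'_{i+1}\sT'_{i+2}\sT'_{i+1}\in\CA_1,\qquad \sT'_a=\sq^{-1}(\sT_a-\sq+1).
\]
Indeed, a nilpotent endomorphism preserving two opposite flags is zero, so the first three factors kill all other walks. On the remaining walks, $\sT_{i+1}$ and $\sT_{i+2}$ act as the usual Hecke operators, with inverses $\sT'_{i+1}$ and $\sT'_{i+2}$. Thus we can \emph{test} $v_i=v_{i+3}$, or $v_i\ne v_{i+3}$, by an element of $\CA_1$.

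Consider the tuples $(c,x)$, where $c=(c_0=o,c_1,c_2)$ is an alcove and, for each $j\in\mathbb Z/3$, $x_j\ne c_j$ is a vertex forming an alcove with $c_{j-1}$ and $c_{j+1}$. Given $c$, each $x_j$ takes $\sq$ values. Let $\mathcal V$ be the space of functions $f(c,x)$ whose sum over any one variable $x_j$ is zero.

A \emph{marking} is a triple $\bp=(p_0,p_1,p_2)$ in $[1,n-1]$ with $p_j\equiv j\pmod 3$ and pairwise distances at least $2$. It attaches to $(c,x)$ the walk with $v_{p_j}=x_j$ and with $v_i=c_i$ at all other positions. So each $f\in\mathcal V$ defines a vector $f_\bp\in\BQ[\CB_e(\BF)]$. Put $\sigma_\bp=s_{p_0}s_{p_1}s_{p_2}$, an involution.

\begin{lemma}\label{lem:proj}
Let $\bp^\circ=(30,1,59)$. Some $\Pi\in\CA_1$ acts as a projector onto $\{f_{\bp^\circ};\ f\in\mathcal V\}$.
\end{lemma}

\begin{proof}
The walks attached to $\bp^\circ$ are characterized by the following condition: $v_i\ne v_{i+3}$ if and only if $i$ or $i+3$ is marked. (Here we use $v_0=v_n=o$.) So the projector $P$ onto their span is a product of tests. On this span, $\rho_j=P\sT_{p_j}P$ acts as $\Sigma_j-1$, where $\Sigma_j$ is summation over $x_j$. Hence $\sq^{-1}\rho_j(\rho_j-\sq+1)\in\CA_1$ acts on it as $1-\Sigma_j/\sq$. Let $\Pi$ be the product of these three elements.
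\end{proof}

\subsection{Moves}
Write $\bp\xrightarrow{w}\bp'$ if some $b\in\CA_{\sigma_\bp w\sigma_{\bp'}}$ satisfies $f_\bp b=f_{\bp'}$ for all $\BF$ and all $f\in\mathcal V$. Arrows can be composed, and their labels multiply. Factors $\pm\sq^{a}$ can be absorbed in $b$. We construct four kinds of arrows.

\smallskip
\emph{Reflection.} Let $i$ be a marked position. Apply $\sT_i$, and test that $v_i$ differs from the vertex three places away (on either available side). This multiplies $f_\bp$ by $-1$. Hence $\bp\xrightarrow{s_i}\bp$.

\smallskip
\emph{Shift.} Let $\bp'$ be a marking obtained by moving a mark from $i$ to $i+3$, where $i\ge3$. Apply $\sT_{i+3}$ and test $v_{i+3}=v_i$. Then apply $\sT_i$ and test $v_i=v_{i-3}$. This sends $f_\bp$ to $f_{\bp'}$, and $s_{i+3}s_i=\sigma_\bp\sigma_{\bp'}$. Hence $\bp\xrightarrow1\bp'$. Symmetrically, a mark at $i\le n-3$ can be moved to $i-3$.

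\smallskip
\emph{Exchange.} Suppose that two marks lie at $\{t+4,t+8\}$ or at $\{t+5,t+7\}$, and that the third lies outside $[t,t+12]\subseteq[0,n]$. Then $v_t=v_{t+3}=\dots=v_{t+12}$, and the link of this vertex is a projective plane. In it we have four flags $\mathsf F_\mu=\{v_{t+3\mu-2},v_{t+3\mu-1}\}$, for $1\le\mu\le4$. Call the vertices of the type of the left mark points, and those of the other type lines. The four flags are
\[
(a,\lambda),\quad(x,\lambda),\quad(c,\lambda'),\quad(c,\lambda),
\]
where $(c,\lambda)$ comes from the alcove, $x\ne c$ and $\lambda'\ne\lambda$ are the marked vertices, and $a=c$. For later use we allow $a$ to be any point of $\lambda$ other than $x$.

Using the operators $\sT_i$, change the line and then the point of $\mathsf F_2$, and change the point and then the line of $\mathsf F_3$. Test $\mathsf F_2=\mathsf F_3$. The result is the sum, over the points $z\ne c$ of $\lambda'$, of the walks with $\mathsf F_2=\mathsf F_3=(z,\ov{zx})$. Now repeat the same four changes. Test that $\mathsf F_1$ and $\mathsf F_2$ have the same point, and that $\mathsf F_3$ and $\mathsf F_4$ have the same line. We obtain
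\begin{equation}\label{eq:exchange}
\sum_{z\in\lambda'\smallsetminus\{c\}}\bigl[(a,\lambda),\ (a,\ov{za}),\ (x,\lambda),\ (c,\lambda)\bigr].
\end{equation}

If $a=c$, this is $\sq$ times the walk attached to the marking $\bp'$ in which the two marks have exchanged their flags. On each of $\mathsf F_2$ and $\mathsf F_3$, the word used has image $(s's)^2=ss'$, where $s$ is the reflection at the old mark and $s'$ is the one at the new mark. So the total image is $\sigma_\bp\sigma_{\bp'}$, and $\bp\xrightarrow1\bp'$.

If $a\ne c$, then $\ov{za}$ runs through all lines through $a$ other than $\lambda$. In this case \eqref{eq:exchange} does not depend on $\lambda'$.

\smallskip
\emph{Leaving an end.} Suppose a mark lies at $j\in\{1,2\}$. Shift it to $j+3$, omitting the last test, which is not available. This gives a sum of walks in which $v_j$ is an arbitrary vertex $a\ne x_j$ forming an alcove with $c_{j-1}$ and $c_{j+1}$. Continue to shift the mark to the right. Each shift copies $a$ into the position just vacated. Then exchange the mark with the next one.

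By the previous paragraph, the terms with $a\ne c_j$ do not depend on the vertex at that next mark. They cancel, because $f\in\mathcal V$. The term with $a=c_j$ gives $\sq f_{\bp'}$, where $\bp'$ is the final marking. So again $\bp\xrightarrow1\bp'$. The right end is symmetric.

\begin{proof}[Proof of Proposition \ref{prop:word}]
Start from $\bp^\circ$, and move the two outer marks off the ends. Shifts and exchanges can then put the three marks in any order. To bring a mark to a given position $i\le30$, make the mark of type $i$ the leftmost one, move the other two to the right of position $30$, and shift it to $i$. If $i\le2$, it comes back by the last kind of move. Positions $i>30$ are treated symmetrically.

So there is a sequence of moves from $\bp^\circ$ to itself that contains exactly one reflection at each $i\in[1,n-1]$. Its label is a Coxeter element. Hence there are an $n$-cycle $w$ and an element $b\in\CA_w$ fixing all $f_{\bp^\circ}$. By Lemma \ref{lem:proj}, $\Pi b\in\CA_w$ acts as a projector onto a copy of $\mathcal V$.

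Write $\Pi b=\sum_\bi\gamma_\bi(\sq)\sT_\bi$, a finite sum over words. Then $\gamma_\bi(1)=0$ unless $\bi$ has image $w$. Let $l$ bound the lengths of these words. Take $\BF=\BF_{Q^\nu}$, and compute the trace of $\Pi b$ composed with $F_Q^{-1}$. On $\mathcal V$, each rational alcove $c$ contributes $(Q-1)^3$. Therefore
\[
\sum_\bi\gamma_\bi(Q^\nu)\,\#X_{\bi,Q}(\BF_{Q^\nu})=(Q^2+Q+1)(Q+1)(Q-1)^3\qquad(\nu\ge1).
\]
By the trace formula, both sides are linear combinations of functions $\nu\mapsto\alpha^\nu$ with $\alpha\ne0$. So the identity persists at $\nu=0$, where it reads
\[
\sum_\bi\gamma_\bi(1)\,\eu(X_{\bi,Q})=(Q^2+Q+1)(Q+1)(Q-1)^3\ne0.
\]
Hence $\eu(X_{\bi,Q})\ne0$ for some word $\bi$ with image $w$.
\end{proof}

\end{document}
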